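\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
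\newcommand{\cZ}{\mathcal Z}
\newcommand{\sW}{\mathsf W}
\newcommand{\rU}{\mathrm U}
\newcommand{\e}{\varepsilon}
\newcommand{\Boo}[1]{[\![#1]\!]}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}

\title{Ultrapowers with only inner automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is relatively consistent with ZFC that there are a nonprincipal ultrafilter $\cU$ on $\bbN$ and a separable II$_1$ factor $M$ such that every automorphism of $M^\cU$ is inner. The factor can be chosen to contain any given separable tracial von Neumann algebra. For the same ultrafilter, we find a type II$_1$ algebra with diffuse center whose ultrapower does not absorb $\ell^\infty(\bbN)$ tensorially. Hence an absorption result that Farah and Vaccaro derived from the Continuum Hypothesis cannot be proved in ZFC.
\end{abstract}

\maketitle

\section{Introduction}

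We study the symmetries that an ultrapower of a tracial von Neumann algebra is bound to have. Under the Continuum Hypothesis (CH) there are very many, since ultrapowers of separable algebras are then saturated. In their work on tensor decompositions of ultrapowers, Farah and Vaccaro use this to show that, if $N$ is of type II$_1$ and has diffuse center, then $N^\cU\cong\ell^\infty(\bbN)\bar\otimes N^\cU$. They suggest that CH should not be needed (\cite[\S 1 and Example~5.1]{FV}). Behind this lies a general problem: does the passage to an ultrapower create, provably in ZFC, any isomorphisms that cannot be seen in the coordinates? Its most basic instance asks whether every ultrapower of a II$_1$ factor has an outer automorphism.

We show that this need not be the case. Throughout, a von Neumann algebra is called \emph{separable} if its predual is, and $R$ is the separable hyperfinite II$_1$ factor.

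\begin{thm}\label{T.inner}
It is relatively consistent with ZFC that there is a nonprincipal ultrafilter $\cU$ on $\bbN$ with the following property. Every separable tracial von Neumann algebra embeds into a separable II$_1$ factor $M$ such that all automorphisms of $M^\cU$ are inner and the fundamental group of $M^\cU$ is trivial.
\end{thm}

Under CH the factor $M^\cU$ has $2^{\aleph_1}$ automorphisms (\cite[Theorem~16.6.3]{Fa19}) and only $\aleph_1$ unitaries. This gives the following.

\begin{coro}
The assertion that every ultrapower of a separable II$_1$ factor by a nonprincipal ultrafilter on $\bbN$ has an outer automorphism is independent of ZFC.
\end{coro}

The factor $M$ is constructed in ZFC, and set theory enters only through one property of $\cU$. We identify a tracial von Neumann algebra $(N,\tau)$ with the upper left corner of $M_2(N)$, which carries the trace $\Tr$ extending $\tau$.

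\begin{defn}
A $*$-homomorphism $\Psi\colon B^\cU\to\prod_\cU N_n$ \emph{lifts} if there are $*$-homomorphisms $\theta_n\colon B\to M_2(N_n)$ such that $\Psi([x_n])=[\theta_n(x_n)]$ for all bounded sequences $(x_n)$ in $B$. A nonprincipal ultrafilter $\cU$ on $\bbN$ is a \emph{lifting ultrafilter} if every such $\Psi$ lifts, whenever the $N_n$ are separable tracial von Neumann algebras and $B=A\bar\otimes R$ with $A$ separable and abelian.
\end{defn}

The $2\times2$ matrices leave room for the automorphisms of $R^\cU$ induced by isomorphisms $p_nRp_n\to R$ with $\tau(p_n)\to1$.

\begin{thm}\label{T.lifting}
After adding $\aleph_2$ Cohen reals to the constructible universe, there is a lifting ultrafilter.
\end{thm}

It is essential for us that $\Psi$ need not be surjective and that the $N_n$ are arbitrary, since we apply the theorem to the restriction of an automorphism of $M^\cU$ to a subalgebra. The same ultrafilters settle the point raised in \cite{FV}.

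\begin{thm}\label{T.center}
There is a separable type II$_1$ von Neumann algebra $N$ with diffuse center such that, for every lifting ultrafilter $\cU$, all automorphisms of $N^\cU$ fix its center pointwise. In particular, $N^\cU$ is not isomorphic to $\ell^\infty(\bbN)\bar\otimes P$ or to $P\oplus P$ for any $P$.
\end{thm}

Theorem~\ref{T.inner} is an analog for ultrapowers of Farah's theorem on the Calkin algebra (\cite{Fa11}). Rigidity of coronas and reduced products is usually derived from forcing axioms; see \cite{FGVV}, and \cite{DT} for tracial reduced products of matrix algebras. For ultraproducts the model is Shelah's \cite{Sh08}. In an extension by $\aleph_3$ Cohen reals, he finds an ultrafilter for which isomorphisms between ultraproducts of suitable countable discrete structures are ultraproducts of isomorphisms. The closest result to ours that we know of is the recent construction of a metric ultraproduct of symmetric groups without outer automorphisms (\cite{sofic}). Separable II$_1$ factors without outer automorphisms were first found by Ioana, Peterson and Popa (\cite{IPP}). Ultraproducts with trivial fundamental group exist in ZFC by work of Ando and Goldbring (\cite{AG}), so the point of Theorem~\ref{T.inner} is the statement about automorphisms.

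Our ultrafilter is built by Shelah's strategy of predicting maps with a diamond sequence and omitting types (\cite{Sh83,Sh08}), though we use none of his theorems. A coding of finite sequences of unitaries by random words then shows that every $\Psi$ as above is given by a sequence of functions. Correcting these to $*$-homomorphisms is an Ulam stability problem, solved for $B=R$ by Alekseev and Thom (\cite{AT}). The factor $M$ is obtained from a rigid inclusion $R\subseteq R\rtimes\Lambda$ by two kinds of HNN extensions. The first ensures that an automorphism of $M^\cU$ is determined by its restriction to $R^\cU$. The second ensures that this restriction, if it lifts, is implemented by a unitary.

\subsection*{Summary of the paper}
Section~\ref{S.prelim} collects background. The ultrafilter is constructed in Section~\ref{S.ultrafilter}, and Theorem~\ref{T.lifting} is proved in Section~\ref{S.lifting}. Sections~\ref{S.factor} and~\ref{S.center} prove Theorems~\ref{T.inner} and~\ref{T.center} from Theorem~\ref{T.lifting} and can be read without any knowledge of forcing. Section~\ref{S.concluding} lists some questions. Appendix~\ref{S.Ulam} proves the stability result in the form that we need, which allows a center.

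\section{Preliminaries}\label{S.prelim}

\subsection{Ultraproducts}
We write $[x_n]$ for the element of a tracial ultraproduct represented by $(x_n)$. For sequences $a,b,\dots$ we put $\Boo{\varphi(a,b,\dots)}=\{n:\varphi(a_n,b_n,\dots)\}$, and we say that $\varphi$ holds \emph{mod $\cU$} if this set belongs to $\cU$. Three standard devices will be used.

\emph{Uniformity.} If $\lim_\cU f_n(x_n)\le c$ for all choices of $x_n\in X_n$, then $\lim_\cU\sup_{X_n}f_n\le c$.

\emph{Saturation.} If $S^0\supseteq S^1\supseteq\cdots$ are sequences of sets, each nonempty mod $\cU$, then some sequence $x$ belongs to every $S^m$ mod $\cU$.

\emph{Averaging.} If a group of unitaries moves a vector $\xi$ by at most $\e$, then the element of least norm in the closed convex hull of the orbit is invariant and within $\e$ of $\xi$. With uniformity this gives, for subalgebras $P_n\subseteq N_n$,
\begin{equation}\label{eq.commutant}
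\textstyle(\prod_\cU P_n)'\cap\prod_\cU N_n=\prod_\cU(P_n'\cap N_n).
\end{equation}

\subsection{Bimodules}
We refer to \cite[\S 2]{Po06b} and \cite{PS} for the following. Let $D$ and $P$ be separable tracial von Neumann algebras. A separable $D$--$P$-bimodule $\cH$ is \emph{$(D,P)$-weakly mixing} if it has no nonzero sub-bimodule of finite right $P$-dimension. Equivalently, $\cH\otimes_P\overline\cH$ has no nonzero $D$-central vectors. Equivalently again, there are $a_m\in\rU(D)$ with $\|\langle\xi,a_m\eta\rangle_P\|_2\to0$ for all $\xi,\eta$ in a dense set of bounded vectors.

This property passes to countable direct sums, to sub-bimodules, and to $\cH\otimes_P\cK$ for any bimodule $\cK$. In particular, it is kept when $P$ is replaced by a subalgebra. If $D$ is diffuse, it holds for \emph{coarse} bimodules, that is, tensor products over $\bbC$ of a left module and a right module.

For $D,P\subseteq N$ we write $D\not\prec_NP$ if $L^2N$ is $(D,P)$-weakly mixing. This holds when $D$ is a II$_1$ factor and $P$ is abelian. Between maximal abelian subalgebras (\emph{masas}) the relation $\prec$ is symmetric (\cite[Theorem~A.1]{Po06a}).

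For $D\subseteq N$, call an inclusion $N\subseteq N^+$ \emph{$D$-mixing} if $L^2N^+\ominus L^2N$ is $(D,N)$-weakly mixing. This notion is transitive. It implies that $D'\cap N^+=D'\cap N$, and that $D\not\prec_{N^+}P$ whenever $P\subseteq N$ and $D\not\prec_NP$.

\subsection{Marked embeddings}\label{S.marked}
Fix a subgroup $\Lambda=\Lambda_0*\Lambda_1*\cdots$ of $\mathrm{SL}_2(\bbZ)$, where each $\Lambda_j$ is free of rank two. Let $\bbT_0\subseteq\bbT$ be the complement of the roots of unity. For $t\in\bbT_0$, let $R_t\cong R$ be generated by unitaries $u_z$, $z\in\bbZ^2$, with $u_zu_{z'}=t^{\det(z,z')}u_{z+z'}$. The $\mathrm C^*$-algebra with these relations has a unique trace. The formula $\sigma_\gamma(u_z)=u_{\gamma z}$ defines an action of $\Lambda$ on $R_t$. It is outer: the absolute values of the Fourier coefficients of a unitary implementing $\sigma_\gamma$ would be invariant under all translations by $\gamma z-z$.

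\begin{definition}
A \emph{marked embedding} of $R_t$ in a II$_1$ factor $N$ is a nonzero $*$-homomorphism $\theta\colon R_t\to M_2(N)$ such that, with $p=\theta(1)$, for each of the two generators $\gamma$ of $\Lambda_0$ some unitary $v_\gamma$ of $pM_2(N)p$ satisfies $v_\gamma\theta(x)v_\gamma^*=\theta(\sigma_\gamma(x))$ for all $x$. It is \emph{irreducible} if $\theta(R_t)'\cap pM_2(N)p=\bbC p$.
\end{definition}

Such a $\theta$ is automatically normal. Two irreducible embeddings with a nonzero intertwiner are conjugate by a partial isometry, and we then call them \emph{equivalent}. The next lemma is a standard use of relative property (T); its second item is essentially due to Nicoara, Popa and Sasyk (\cite{NPS}).

\begin{lemma}\label{L.marked}
Let $N$ be a separable II$_1$ factor.
\begin{enumerate}
\item\label{1.marked} Each $R_t$ has only countably many irreducible marked embeddings in $N$, up to equivalence.
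\item\label{2.marked} Only countably many $R_t$ have a marked embedding in $N$.
\item\label{3.marked} Suppose that $N$ is generated by an increasing sequence of subalgebras $N_k$, and let $E_k$ be the conditional expectation onto $M_2(N_k)$. If $\theta$ is marked, then $\sup_{\|x\|\le1}\|\theta(x)-E_k\theta(x)\|_2\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Bu}, $\bbZ^2$ has relative property (T) in $G=\bbZ^2\rtimes\Lambda_0$. As $\bbZ^2$ is normal, there is a finite $\Delta\subseteq G$ containing the identity such that, in any unitary representation, an almost $\Delta$-invariant vector is close to a $\bbZ^2$-invariant one. Since $\Lambda_0$ is free, a marked embedding gives a projective representation $V_{(z,\gamma)}=\theta(u_z)v_\gamma$ of $G$, whose cocycle depends only on $t$.

Among uncountably many marked embeddings we can find two, of $R_t$ and $R_{t'}$, such that $\max_{g\in\Delta}\|V_g-V_g'\|_2/\|p\|_2$ is as small as we wish. The vector $pp'$ is then almost $\Delta$-invariant for $\pi(g)\xi=V_g\xi V_g'^*$ on $pL^2(M_2(N))p'$. If $t=t'$, then $\pi$ is a representation and a $\bbZ^2$-invariant vector is an intertwiner. This proves \eqref{1.marked}.

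If \eqref{2.marked} fails, we can also arrange that $t/t'\in\bbT_0$. The representation $\pi\otimes\bar\pi$ has a nonzero $\bbZ^2$-invariant vector, so $\pi(\bbZ^2)$ preserves a nonzero finite-dimensional subspace. The commutator of the two generators is $(t/t')^2$, and taking determinants gives a contradiction.

For \eqref{3.marked}, let $e_k$ be the Jones projection and let $\xi_k=pe_kp$, viewed in the $L^2$-space of the basic construction. For a unitary $y$ of $pM_2(N)p$ we have $\langle y\xi_ky^*,\xi_k\rangle=\|E_ky\|_2^2\to\Tr(p)$. So the distance from $\xi_k$ to the $\theta(R_t)$-central vectors tends to zero. Therefore $\|E_k\theta(u)\|_2^2\to\Tr(p)$ uniformly in $u\in\rU(R_t)$.
\end{proof}

\subsection{Forcing with Cohen reals}\label{S.Cohen}
Let $(c_\gamma)_{\gamma<\omega_2}$ be Cohen generic over the constructible universe $\mathbf L$, and work in the extension. By a \emph{real} we mean a set of hereditarily finite sets, or an object canonically coded by one. For $1\le\alpha<\omega_2$, let $\sW_\alpha$ be the set of reals in $\bigcup_{\beta<\alpha}\mathbf L[(c_\gamma)_{\gamma\le\beta}]$. This is a continuous increasing chain that exhausts the reals. Each $\sW_\alpha$ has size $\aleph_1$ and is closed under arithmetical definitions. We need four facts.
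\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} There is $x\in\sW_{\alpha+1}\cap\prod_n\bbN^n$ such that $\Boo{x\notin S}\ne\emptyset$ whenever $S=(S_n)\in\sW_\alpha$ and $S_n\subsetneq\bbN^n$ for infinitely many $n$.
\item\label{C2} For every real $T$ there is a countable family $\cC_\alpha(T)\subseteq\sW_\alpha$ of subsets of $T$ such that every subset of $T$ in $\sW_\alpha$ is included in a member of $\cC_\alpha(T)$.
\item\label{C3} The principle $\diamondsuit$ holds on $\{\alpha<\omega_2:\operatorname{cf}\alpha=\omega_1\}$.
\item\label{C4} There are stationary sets $\Sigma_\alpha\subseteq\omega_1$, $\alpha<\omega_2$, with countable pairwise intersections.
\end{enumerate}

For \ref{C1}, regard $c_\alpha$ as a Cohen generic point of $\prod_n\bbN^n$. Item \ref{C2} is the weak Freese--Nation property of \cite{FKS}. To prove it, note that over any model $V=\mathbf L[(c_\gamma)_{\gamma<\beta}]$ the real $T$ is added by a generic filter $H$ on a countable poset. A subset of $T$ in $V$ is included in $\{a:q\Vdash\check a\in\dot T\}$ for some $q\in H$, and $\sW_\alpha$ consists of the reals of countably many such models $V$. Items \ref{C3} and \ref{C4} hold in $\mathbf L$, the latter by $\diamondsuit_{\omega_1}$. They persist because the forcing is ccc and of size $\aleph_2$, so that stationary sets are preserved and the diamond sequence can predict names.

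\section{The ultrafilter}\label{S.ultrafilter}

A \emph{gauge} is a sequence $d=(d_n)$ of pseudometrics on $\bbN$. A set $T_n\subseteq\bbN^2$ is \emph{$K$-thin} for $d_n$ if no section $\{b:(a,b)\in T_n\}$ contains $K$ points at pairwise distance greater than $2$. A sequence $T=(T_n)$ is \emph{thin} for $d$ if there is $K$ such that every $T_n$ is $K$-thin for $d_n$. Finite unions of thin sequences are thin. A family of thin sequences \emph{covers} $z\in(\bbN^2)^\bbN$ if $z$ belongs to one of its members modulo the ultrafilter at hand.

\begin{theorem}\label{T.thin}
In the model of \S\ref{S.Cohen} there is a nonprincipal ultrafilter $\cU$ with the following property. Let $d$ be a gauge and let $F_0,F_1\colon\bbN^\bbN\to\bbN^\bbN$ be arbitrary functions. Suppose that for every $x\in\prod_n\bbN^n$ there is a thin $T$ such that, for all $i,g\in\bbN^\bbN$,
\[
x(i)=g\ \text{ mod }\cU\quad\Longrightarrow\quad(F_0(i),F_1(g))\in T\ \text{ mod }\cU.
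\]
Then a single countable family of thin sequences covers $(g,F_1(g))$ for all $g\in\bbN^\bbN$.
\end{theorem}

We construct $\cU$ as the union of ultrafilters $\cU_\alpha$ of the Boolean algebras $\mathcal P(\bbN)\cap\sW_\alpha$. We first analyze one step.

\subsection{Small sets}\label{S.small}
Fix $\alpha$, a nonprincipal $\cU_\alpha$, and a gauge $d\in\sW_\alpha$. Let
\[
\textstyle J=\{i\in\bbN^\bbN\cap\sW_\alpha:\lim_{\cU_\alpha}i_n/n=0\},
\]
ordered mod $\cU_\alpha$. For $1\le k\le k'$, a set $S_n\subseteq\bbN^n$ is \emph{$(k',k)$-porous} if every sequence of length $\lfloor n/k'\rfloor$ has an extension of length $\lfloor n/k\rfloor$ with no extension in $S_n$. Call $S=(S_n)\in\sW_\alpha$ \emph{small} if for every $k$ there is $k'\ge k$ such that $S$ is $(k',k)$-porous mod $\cU_\alpha$. The union of a $(k'',k')$-porous set and a $(k',k)$-porous set is $(k'',k)$-porous, so finite unions of small sets are small.

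Suppose that $S\in\sW_\alpha$ is not small, as witnessed by $k$. For $\cU_\alpha$-almost all $n$ there is a shortest $s_n$, of length at most $\lfloor n/k\rfloor$, such that all its extensions of length $\lfloor n/k\rfloor$ extend to elements of $S_n$. Take the lexicographically first one. Then $|s|=(|s_n|)$ belongs to $J$. We call $(s,k)$ a \emph{stem} of $S$.

\begin{lemma}\label{L.vote}
Let $S$ have stem $(s,k)$, and let $(T_{n,y})_{y\in S_n}$ be a family in $\sW_\alpha$ of sets that are $K$-thin for $d_n$.
\begin{enumerate}
\item\label{1.vote} Some countable family of thin sequences in $\sW_\alpha$ covers every $z\in\sW_\alpha$ for which $\{y\in S:z\notin T_y\}$ is small.
\item\label{2.vote} Let $i\in J$ with $i\ge|s|$, and let $a\in\bbN^\bbN\cap\sW_\alpha$. Some countable family of thin sequences in $\sW_\alpha$ covers every $(g,b)\in\sW_\alpha$ for which $\{y\in S:y(i)=g,\ (a,b)\notin T_y\}$ is small.
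\end{enumerate}
\end{lemma}

\begin{proof}
We prove \eqref{2.vote}. Fix integers $k=k_0\le k_1\le\dots\le k_K$. Consider the $n$ for which $s_n$ has the stem property and $|s_n|\le i_n<\lfloor n/k_K\rfloor$. For these, let $T_n^*$ be the set of $(g,b)\in\bbN^2$ such that
\[
\{y\in S_n:y(i_n)=g,\ (a_n,b)\notin T_{n,y}\}
\]
is $(k_{j+1},k_j)$-porous for all $j<K$. For other $n$ let $T_n^*=\emptyset$. The countably many sequences $T^*$ so obtained cover the required pairs.

Suppose $(g,b_0),\dots,(g,b_{K-1})\in T_n^*$. Extend $s_n$ to length $\lfloor n/k_K\rfloor$, with value $g$ at $i_n$. Apply porosity once for each $b_j$, reaching length $\lfloor n/k\rfloor$, and extend the result to some $y\in S_n$. Then $(a_n,b_j)\in T_{n,y}$ for all $j$. Hence $T_n^*$ is $K$-thin.

The proof of \eqref{1.vote} is the same, using the sets $\{y\in S_n:z\notin T_{n,y}\}$ for $z\in\bbN^2$ and omitting all reference to $i_n$.
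\end{proof}

Take $x$ as in \ref{C1}. Call $Y\subseteq\bbN$ \emph{positive} if it is not included in $\Boo{x\in S}$ for any small $S$. By \ref{C1}, the sets that are not positive form a proper ideal. This ideal contains the complement of every member of $\cU_\alpha$.

\begin{lemma}\label{L.positive}
Let $Y$ be positive and let $T$ be thin, neither of them necessarily in~$\sW_\alpha$.
\begin{enumerate}
\item\label{1.positive} There is a countable family $\cT(Y,T)$ of thin sequences in $\sW_\alpha$ such that $Y\cap\Boo{z\notin T}$ is positive for every $z\in\sW_\alpha$ that it does not cover.
\item\label{2.positive} There is a countable set $J(Y,T)\subseteq J$ such that the following holds for each of its upper bounds $i\in J$ and each $a\in\bbN^\bbN\cap\sW_\alpha$. There is a countable family of thin sequences in $\sW_\alpha$ such that $Y\cap\Boo{x(i)=g,\ (a,b)\notin T}$ is positive for every $(g,b)\in\sW_\alpha$ that it does not cover.
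\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that every $T_n$ is $K$-thin, and let
\[
\widehat T=\{(n,y,w):y\in\bbN^n,\ w\in\bbN^2,\text{ and }(n\notin Y\text{ or }y\ne x_n\text{ or }w\in T_n)\}.
\]
For $T'\in\cC_\alpha(\widehat T)$, let $S(T')_n$ be the set of $y\in\bbN^n$ such that the section $T'_{n,y}$ is $K$-thin. We have $Y\subseteq\Boo{x\in S(T')}$, so $S(T')$ is not small. Choose a stem for each $S(T')$, and let $J(Y,T)$ be the set of their lengths. In both items, take the union over $T'$ of the families given by Lemma~\ref{L.vote}.

Suppose that $z\in\sW_\alpha$ and $Y\cap\Boo{z\notin T}\subseteq\Boo{x\in S}$ with $S$ small. Then $\{(n,y,z_n):y\notin S_n\}$ is a subset of $\widehat T$ in $\sW_\alpha$, so it is included in some $T'\in\cC_\alpha(\widehat T)$. Thus $\{y\in S(T'):z\notin T'_y\}\subseteq S$ is small, and $z$ is covered. For \eqref{2.positive}, argue in the same way with $\{(n,y,(a_n,b_n)):y\notin S_n,\ y(i_n)=g_n\}$.
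\end{proof}

\subsection{The recursion}
\begin{proof}[Proof of Theorem~\ref{T.thin}]
Let $\cU_1$ be nonprincipal, and take unions at limit stages. By \ref{C3}, fix a sequence that predicts the restrictions to $\sW_\alpha$ of triples $(d,F_0,F_1)$. Call a stage $\alpha$ \emph{active} if the prediction consists of a gauge $d^\alpha\in\sW_\alpha$ and self-maps $F_0,F_1$ of $\bbN^\bbN\cap\sW_\alpha$, and the following hold with respect to $\cU_\alpha$.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} No countable family of thin sequences in $\sW_\alpha$ covers $(g,F_1(g))$ for all $g\in\sW_\alpha$.
\item\label{A2} Every countable subset of $J$ has an upper bound in $J$.
\end{enumerate}
At an active stage $\beta$ we will choose $z_\xi^\beta\in(\bbN^2)^\bbN\cap\sW_\beta$ for $\xi\in\Sigma_\beta$. We maintain the following statement, which passes to limit stages.
\begin{enumerate}
\item[$(*)_\alpha$] If $\beta<\alpha$ is active and $T\in\sW_\alpha$ is thin for $d^\beta$, then the set of $\xi\in\Sigma_\beta$ with $z_\xi^\beta\in T$ mod $\cU_\alpha$ is nonstationary.
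\end{enumerate}

Suppose that $\cU_\alpha$ is given, and use the notation of \S\ref{S.small}. Remove a countable set from each $\Sigma_\beta$, $\beta<\alpha$, to obtain pairwise disjoint sets $\Sigma_\beta'$, $\beta\le\alpha$, with $\Sigma_\alpha'=\Sigma_\alpha$. Write $\sW_{\alpha+1}=\{r_\xi:\xi<\omega_1\}$. For active $\beta\le\alpha$, let $\cZ_\xi^\beta$ consist of the finite unions of those $r_\eta$, $\eta<\xi$, that are thin for $d^\beta$.

We build a continuous increasing chain of countable families $\cY_\xi\subseteq\sW_{\alpha+1}$ of positive sets, each closed under finite intersections. Let $\cY_0=\{\bbN\}$. At step $\xi$ we first apply the relevant one of the following rules, if there is one.
\begin{enumerate}[label=(\roman*)]
\item\label{rule1} Suppose that $\xi\in\Sigma_\beta'$ with $\beta<\alpha$ active. If all sets $Y\cap\Boo{z_\xi^\beta\notin T}$, for $Y\in\cY_\xi$ and $T\in\cZ_\xi^\beta$, are positive, then add them.
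\item\label{rule2} Suppose that $\alpha$ is active and $\xi\in\Sigma_\alpha$. By \ref{A2}, choose $i_\xi\in J$ bounding $J(Y,T)$ for all $Y\in\cY_\xi$ and $T\in\cZ_\xi^\alpha$. By \ref{A1} and Lemma~\ref{L.positive}\eqref{2.positive} with $a=F_0(i_\xi)$, there is $g_\xi\in\sW_\alpha$ such that, for $z_\xi^\alpha=(F_0(i_\xi),F_1(g_\xi))$, all the corresponding sets $Y\cap\Boo{x(i_\xi)=g_\xi,\ z_\xi^\alpha\notin T}$ are positive. Add them.
\end{enumerate}
After that, if $r_\xi\subseteq\bbN$, add either $r_\xi$ or its complement, so that finite intersections remain positive, and close under intersections. The union of the chain generates an ultrafilter $\cU_{\alpha+1}$. It consists of positive sets, so it extends $\cU_\alpha$.

We check $(*)_{\alpha+1}$. For $\beta=\alpha$ it is immediate from \ref{rule2}. Let $\beta<\alpha$ be active. For $\eta<\omega_1$, let $X_\eta$ be the set of $\xi\in\Sigma_\beta$ such that $z_\xi^\beta$ is covered by $\cT(Y,T)$ for some $Y\in\cY_\eta$ and $T\in\cZ_\eta^\beta$. By $(*)_\alpha$ each $X_\eta$ is nonstationary, and hence so is their diagonal union. If $\xi\in\Sigma_\beta'$ is a limit ordinal outside this union, then continuity of the chains and Lemma~\ref{L.positive}\eqref{1.positive} show that the sets in \ref{rule1} were added. This proves $(*)_{\alpha+1}$.

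Let $\cU=\bigcup_\alpha\cU_\alpha$, and suppose that $(d,F_0,F_1)$ is a counterexample to the theorem. Then \ref{A1} holds in the full universe by assumption, and \ref{A2} holds there by saturation. The countable subsets of each $\sW_\beta$ have a cofinal family of size $\aleph_1$. So there is a club of $\alpha$ such that $\sW_\alpha$ contains $d$, is closed under $F_0$ and $F_1$, and contains witnesses to \ref{A1} and \ref{A2} for all countable subsets of all $\sW_\beta$, $\beta<\alpha$. Take $\alpha$ in this club, of cofinality $\omega_1$, at which the prediction is correct. This stage is active. Apply the hypothesis of the theorem to the sequence $x$ used at stage $\alpha$. It gives a thin $T$ that contains every $z_\xi^\alpha$ mod $\cU$. This contradicts $(*)_\gamma$ for large $\gamma$.
\end{proof}

\section{From homomorphisms to sequences of maps}\label{S.lifting}

In this section $B=A\bar\otimes R$, with $A$ separable and abelian.

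\subsection{Coding by random words}
We show that three unitaries can store any finite list of unitaries. The entries are read off by conjugation with unitaries that do not depend on the list.

\begin{lemma}\label{L.coding}
For all $n\ge1$ and $\e>0$ there are $c_0,\dots,c_{n-1}\in\rU(B)$ with the following property. For all $g_0,\dots,g_{n-1}\in\rU(B)$ there are $a,b,e\in\rU(B)$ such that
\[
\|g_i-a\,c_ibc_i^*\,e\|_2<\e,\qquad i<n.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the set of pairs $(j,t)$, where $j$ is a word of length $m$ over $\{0,\dots,n-1\}$ and $t<m$. Let $j^{t,i}$ be $j$ with its $t$-th letter replaced by $i$. A word $j'$ is the first coordinate of $m$ elements of $Z$. It equals $j^{t,i}$ for $n\nu_i(j')$ elements $(j,t)$, where $\nu_i$ counts the occurrences of $i$. The mean of $|n\nu_i/m-1|$ over all words is at most $\sqrt{n/m}$. Hence there is a permutation $\pi_i$ of $Z$ such that the first coordinate of $\pi_i(j,t)$ is $j^{t,i}$, except on a fraction at most $\sqrt{n/m}$ of $Z$. Take $m$ with $2(n/m)^{1/4}<\e/2$.

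Fix a unital copy of $M_Z(\bbC)$ in $R$, with diagonal projections $p_z$. Let $c_i$ be the permutation matrix with $c_ip_{\pi_i(z)}c_i^*=p_z$.

The given $g_i$ can be approximated by unitaries commuting with some unital copy of $M_Z(\bbC)$ in $R$, and all such copies are conjugate. So there are unitaries $v$ and $h_i$ such that $h_i$ commutes with our fixed copy and $\|g_i-vh_iv^*\|_2<\e/2$. Summing over $z=(j,t)$, put
\[
a_0=\sum_zp_z(h_{j_0}\cdots h_{j_{t-1}})^*,\quad
b=\sum_zp_zh_{j_0}\cdots h_{j_{m-1}},\quad
e_0=\sum_zp_z(h_{j_{t+1}}\cdots h_{j_{m-1}})^*.
\]
Then $p_za_0c_ibc_i^*e_0=p_zh_i$ for every nonexceptional $z$. Take $a=va_0$ and $e=e_0v^*$.
\end{proof}

\subsection{Product form}
A map $\Psi\colon B^\cU\to\prod_\cU N_n$ is of \emph{product form} if there are functions $\varphi_n\colon B\to N_n$ such that $\|\varphi_n(x)\|\le2\|x\|$ and $\Psi([x_n])=[\varphi_n(x_n)]$ for all bounded sequences.

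\begin{proposition}\label{P.product}
If $\cU$ is as in Theorem~\ref{T.thin} and the $N_n$ are separable, then every unital $*$-homomorphism $\Psi\colon B^\cU\to\prod_\cU N_n$ is of product form.
\end{proposition}

\begin{proof}
Fix functions $u\colon\bbN\to\rU(B)$ and $v_n\colon\bbN\to\rU(N_n)$ with dense ranges. For $g\in\bbN^\bbN$ write $u(g)=[u(g_n)]$ and $v(g)=[v_n(g_n)]$. All unitaries of the two ultraproducts have these forms. Let $c_{n,i}$ be given by Lemma~\ref{L.coding} with $\e=1/n$, and put $c_{n,i}=1$ for $i\ge n$. For $y\in\bbN^n$ choose $a_n(y),b_n(y),e_n(y)\in\bbN$ such that
\begin{equation}\label{eq.code}
\|u(y(i))-u(a_n(y))\,c_{n,i}u(b_n(y))c_{n,i}^*\,u(e_n(y))\|_2<1/n,\qquad i<n.
\end{equation}
Choose $F_0$ and $F_1$ so that $v(F_0(i))=\Psi([c_{n,i_n}])$ and $v(F_1(g))=\Psi(u(g))$. Fix $\delta>0$.

\emph{Step 1: countably many approximations.} Use the gauge $d_n(k,l)=\|v_n(k)-v_n(l)\|_2/\delta$. Given $x\in\prod_n\bbN^n$, let the unitaries $a_n',b_n',e_n'$ represent the images under $\Psi$ of $u(a(x))$, $u(b(x))$, $u(e(x))$. The sets
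\[
T_n=\{(k,l):\|a_n'v_n(k)b_n'v_n(k)^*e_n'-v_n(l)\|_2\le\delta\}
\]
are $2$-thin, and by \eqref{eq.code} they verify the hypothesis of Theorem~\ref{T.thin}. A $K$-thin set lies within distance $2$ of the graphs of $K$ functions. We therefore get countably many sequences $f=(f_n)$ of functions $\bbN\to\rU(N_n)$ such that, for every $g$, one of them satisfies $\|\Psi(u(g))-[f_n(g_n)]\|_2\le2\delta$.

Enumerate all triples $(f,f',f'')$ of these sequences. For the $m$-th triple, and for $i\in\bbN^\bbN$ and $y\in\bbN^n$, put
\[
H_n^{m,i}(y)=f_n(a_n(y))\,v_n(F_0(i)_n)\,f_n'(b_n(y))\,v_n(F_0(i)_n)^*\,f_n''(e_n(y)).
\]
By \eqref{eq.code}, for every $x$ there is $m$ such that
\begin{equation}\label{eq.sigma}
\|\Psi(u(x(i)))-[H_n^{m,i}(x_n)]\|_2\le6\delta\quad\text{for all $i$ with $i_n<n$ mod $\cU$}.
\end{equation}

\emph{Step 2: one approximation.} For $S\subseteq\bbN^n$, $i<n$ and $g\in\bbN$, let $S[i,g]=\{y\in S:y(i)=g\}$. Define a rank as follows: $\rk S\le0$ if and only if $S=\emptyset$, and $\rk S\le r+1$ if and only if for every $i<n$ there is $g$ with $\rk S[i,g]\le r$. The rank is monotone, and induction on the number of free coordinates gives $\rk\bbN^n=n+1$. It is also subadditive, by induction on $\rk S+\rk S'$: if $S\ne\emptyset$ and $i$ is given, choose $g$ that lowers the rank of $S$, and note that the rank of $S'$ does not increase.

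We try to construct $S^0\supseteq S^1\supseteq\cdots$ with $\lim_\cU\rk S_n^m=\infty$, starting from $S_n^0=\bbN^n$. Given $S^m$, let $r_n=\rk S_n^m-1$. When $r_n\ge1$, choose $i_n$ such that $\rk S_n^m[i_n,g]\ge r_n$ for all $g\in\bbN$. For $w\in\rU(N_n)$ put
\[
X_n(g,w)=\{y\in S_n^m[i_n,g]:\|H_n^{m,i}(y)-w\|_2>7\delta\}.
\]
If for some $g\in\bbN^\bbN$ the ranks of the sets $X_n(g_n,v_n(F_1(g)_n))$ tend to infinity along $\cU$, let these sets be $S_n^{m+1}$. Then \eqref{eq.sigma} fails for this $m$ whenever $x\in S^{m+1}$ mod $\cU$. By saturation, the construction must stop at some $m$.

For this $m$, let $\varphi_n^\delta(g)$ be a unitary $w$ with $\rk X_n(g,w)<r_n/2$ if there is one, and $1$ otherwise. If $w$ and $w'$ both qualify, then by subadditivity $X_n(g,w)\cup X_n(g,w')\ne S_n^m[i_n,g]$, so $\|w-w'\|_2\le14\delta$. Since the construction stopped, for every $g\in\bbN^\bbN$ the unitary $v_n(F_1(g)_n)$ qualifies for $g_n$ mod $\cU$. Hence
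\[
\|\Psi(u(g))-[\varphi_n^\delta(g_n)]\|_2\le14\delta\quad\text{for all }g\in\bbN^\bbN.
\]

\emph{Step 3: the limit.} By uniformity, $\lim_\cU\sup_g\|\varphi_n^{1/k}(g)-\varphi_n^{1/l}(g)\|_2\le28/k$ for $k\le l$. Let $l(n)\le n$ be largest such that this supremum is at most $29/k$ for all $k\le l\le l(n)$. Then $\lim_\cU l(n)=\infty$, and $\Psi(u(g))=[\varphi_n^{1/l(n)}(g_n)]$ for all $g$. To define $\varphi_n(x)$, write $x$ as a combination of four unitaries with coefficients of modulus at most $\|x\|/2$. Approximate each of them within $1/n$ by some $u(g)$, and replace it by $\varphi_n^{1/l(n)}(g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.lifting}]
Take $\cU$ as in Theorem~\ref{T.thin}. By passing to corners of the $N_n$, we may assume that $\Psi$ is unital. It is of product form by Proposition~\ref{P.product}, and so it lifts by Proposition~\ref{P.Ulam}.
\end{proof}

\section{A factor with rigid ultrapowers}\label{S.factor}

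\subsection{Admissible triples}
Identify $R$ with $R_t$ for a fixed $t\in\bbT_0$, and let $Q=R\rtimes\Lambda$, with canonical unitaries $w_\gamma$. For $I\subseteq\{1,2,\dots\}$, let $\Lambda_I$ be generated by the $\Lambda_j$ with $j\in I$, and let $Q_I=L(\Lambda_I)\subseteq Q$. We use the abbreviations $Q_j$ and $Q_{>r}$.

The factor $Q$ is a twisted group algebra of $\bbZ^2\rtimes\Lambda$. All orbits of $\bbZ^2$ on $(\bbZ^2\rtimes\Lambda)/\Lambda_I$ are infinite. So are those of $\Lambda_j$, except for the trivial coset when $j\in I$, because nonzero vectors of $\bbZ^2$ have cyclic stabilizers and $\Lambda$ is a free product. Therefore $R\not\prec_QQ_I$, and for $N=Q$ and $j\ge1$ we have
\begin{equation}\label{eq.group}
\begin{cases}
Q_j\not\prec_NQ_I&\text{if }j\notin I,\\
L^2N\ominus L^2Q_I\text{ is $(Q_j,Q_I)$-weakly mixing}&\text{if }j\in I.
\end{cases}
\end{equation}

\begin{definition}
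Let $N\supseteq Q$ be a separable II$_1$ factor, let $r\in\bbN$, and let $\cA$ be a finite set of masas of $R$. The triple $(N,r,\cA)$ is \emph{admissible} if the following hold.
\begin{enumerate}[label=(\alph*)]
\item\label{a} $R'\cap N=\bbC$, every $A\in\cA$ is a masa of $N$, and $L^2N\ominus L^2Q_j$ is $(Q_j,Q_j)$-weakly mixing for all $j\ge1$.
\item\label{b} $D\not\prec_NQ_{>r}$ for all $D\in\{R,Q_1,\dots,Q_r\}\cup\cA$.
\item\label{c} The inclusion $Q\subseteq N$ is $Q_j$-mixing for all $j>r$.
\end{enumerate}
An \emph{extension} is an admissible triple $(N^+,r^+,\cA^+)$ such that $N\subseteq N^+$ is $R$-mixing, $r\le r^+$, and $\cA\subseteq\cA^+$.
\end{definition}

By \ref{c}, an admissible triple satisfies \eqref{eq.group} for $j>r$. For every separable tracial $P$ the triple $(Q*P,0,\emptyset)$ is admissible, since $L^2(Q*P)\ominus L^2Q$ is coarse.

We will use tracial HNN extensions (\cite{Ue,FiV}). Suppose that $N^+$ is an HNN extension of $N$ with finitely many stable letters, and let $\cT$ consist of these letters and their inverses. For $t\in\cT$ let $P_t\subseteq N$ be the associated subalgebra, so that $t^*P_tt=P_{t^*}$. Call $D\subseteq P_t$ \emph{$t$-isolated} if $L^2N\ominus L^2P_t$ is $(D,P_t)$-weakly mixing and $D\not\prec_NP_{t'}$ for all $t'\in\cT\setminus\{t\}$.

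\begin{lemma}\label{L.HNN}
Let $D\subseteq N$.
\begin{enumerate}
\item\label{1.HNN} If $D\not\prec_NP_t$ for all $t\in\cT$, then $N\subseteq N^+$ is $D$-mixing.
\item\label{2.HNN} If $D$ is $t$-isolated and $t^*Dt$ is $t^*$-isolated, then $L^2N^+\ominus(L^2N\oplus tL^2N)$ is $(D,N)$-weakly mixing.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cW_t$ be the closed span of the reduced words $tx_1t_2x_2\cdots t_mx_m$. By the normal form,
\[
L^2N^+\ominus L^2N=\bigoplus_{t\in\cT}L^2N\otimes_{P_t}\cW_t.
\]
This gives \eqref{1.HNN}, which is well known (compare \cite[Theorem~1.1]{IPP}). In case \eqref{2.HNN} it shows that everything outside $L^2N\oplus\cW_t$ is weakly mixing. Moreover,
\[
t^*\cW_t=L^2N\oplus\big((L^2N\ominus L^2P_{t^*})\otimes_{P_{t^*}}\cW_{t^*}\big)\oplus\bigoplus_{t'\ne t^*}L^2N\otimes_{P_{t'}}\cW_{t'},
\]
and all summands but the first are $(t^*Dt,N)$-weakly mixing.
\end{proof}

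\subsection{Factoring a unitary}
Call a unitary $u$ \emph{special} if, for some $i,j\ge1$, it conjugates $\{w_\gamma:\gamma\in\Lambda_i\}$ onto $\{w_\gamma:\gamma\in\Lambda_j\}$. Inverses of special unitaries are special.

\begin{lemma}\label{L.factor}
If $(N,r,\cA)$ is admissible and $g\in\rU(N)$, then $g$ is a product of four special unitaries in some extension $(N^+,r+8,\cA)$.
\end{lemma}

\begin{proof}
Write $D_j=Q_{r+j}$ for $1\le j\le8$. Let $\widetilde N=N*L(\bbZ)$, with free Haar unitary $h_1$, and let $h_2=gh_1$. Each $h_l$ is a Haar unitary that is free from $N$ and generates $\widetilde N$ together with $N$. The inclusion $N\subseteq\widetilde N$ is $D$-mixing for every diffuse $D\subseteq N$. Consider the subalgebras
\[
P_1^-=D_1*h_1D_2h_1^*,\quad P_1^+=D_3*D_4,\quad
P_2^-=D_5*h_2D_6h_2^*,\quad P_2^+=D_7*D_8.
\]
Let $N^+$ be the HNN extension of $\widetilde N$ in which $t_l$ conjugates $P_l^-$ onto $P_l^+$, matching the four canonical generators in order. Then $t_l$ and $t_lh_l$ are special, and
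\[
g=t_2^*\,(t_2h_2)\,(t_1h_1)^*\,t_1.
\]
It remains to prove that $(N^+,r+8,\cA)$ is an extension.

We first describe $L^2\widetilde N$ as an $N$--$P$-bimodule, where $P=P_1^-$ and $h=h_1$. Put $N_i=h^iNh^{-i}$, and let $\widehat N$ be the free product of the $N_i$, $i\in\bbZ$. Then $L^2\widetilde N=\bigoplus_ih^{-i}L^2\widehat N$, and $N$ acts on the $i$-th summand through $N_i$. The algebra $P$ is the free product of subalgebras $C_i\subseteq N_i$, where $C_0=D_1$, $C_1=hD_2h^*$, and $C_i=\bbC$ otherwise. Sorting reduced words by their last letter orthogonal to the corresponding $C_j$, we get
\[
L^2\widehat N=L^2P\oplus\bigoplus_j\cK_j\otimes\big((L^2N_j\ominus L^2C_j)\otimes_{C_j}L^2P\big).
\]
Here $\cK_j$ is spanned by the reduced words that do not end in $N_j$, including the empty word. The spaces $\cK_j$ for $j\ne i$, and $\cK_i\ominus\bbC$, are left $N_i$-modules. So, as an $N_i$--$P$-bimodule, $L^2\widehat N$ is the sum of $L^2N_i\otimes_{C_i}L^2P$ and coarse bimodules. Consequently
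\begin{equation}\label{eq.free}
L^2\widetilde N=(L^2N\otimes_{D_1}L^2P)\oplus(L^2N\otimes_{D_2}h^*L^2P)\oplus(\text{coarse bimodules}).
\end{equation}
The analogous formula holds for $P_2^-$.

Let $D$ be $R$, a member of $\cA$, or some $Q_j$ other than $D_1,\dots,D_8$. By \ref{b}, \eqref{eq.group} and \eqref{eq.free}, we have $D\not\prec_{\widetilde N}P_l^\pm$. By Lemma~\ref{L.HNN}\eqref{1.HNN}, $N\subseteq N^+$ is $D$-mixing, so all requirements concerning $D$ persist. In particular, $N^+$ is a factor.

By \eqref{eq.group} and \eqref{eq.free}, each of the eight free factors displayed in the definition of the $P_l^\pm$ is isolated for the associated subalgebra containing it. For $h_1D_2h_1^*$, for instance, \eqref{eq.free} shows that $L^2\widetilde N\ominus h^*L^2P$ is $(D_2,P)$-weakly mixing, and we multiply by $h$ on the left. Now fix $j\le8$. One of $t_l$, $t_lh_l$ and their inverses, call it $u$, satisfies $u^*D_ju=D_{j'}$ with $j'\ne j$. By Lemma~\ref{L.HNN}\eqref{2.HNN},
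\[
L^2N^+\ominus(L^2\widetilde N\oplus uL^2\widetilde N)
\]
is $(D_j,\widetilde N)$-weakly mixing. By \eqref{eq.group} applied to $D_{j'}$, the summand $uL^2\widetilde N$ is both $(D_j,D_j)$- and $(D_j,Q_{>r+8})$-weakly mixing. Together with \eqref{eq.group} for $D_j$, this gives \ref{a} and \ref{b} for $D_j$.
\end{proof}

\subsection{Spoiling an embedding}
The next lemma follows Popa's method of building masas by successive refinements (\cite{Po19,Po21}).

\begin{lemma}\label{L.masa}
If $\cH$ is a separable $R$-bimodule without nonzero central vectors, then there is a masa $A\subseteq R$ such that $\cH$ is $(A,A)$-weakly mixing.
\end{lemma}

\begin{proof}
Let $(\xi_i)$ be a dense sequence of left and right bounded vectors, and let $(x_i)$ be dense in the unit ball of $R$. We construct finite-dimensional abelian algebras $\bbC=A_1\subseteq A_2\subseteq\cdots$. Suppose that $A_m$ is given. For each of its minimal projections $e$, write $eRe$ as the closure of an increasing union of matrix algebras $M_d(\bbC)$, where $d$ runs over the powers of two. Let $a_e$ be independent, uniformly distributed, trace zero symmetries in these copies of $M_d(\bbC)$, and let $a=\sum_ea_e$.

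We have $\bbE a_e=0$. The covariance of $a_e$ is invariant under conjugation, so $\bbE(a_e\otimes a_e)$ is the average of $s\otimes s$ over the $d^2-1$ nontrivial tensor products $s$ of Pauli matrices. Therefore
\[
\bbE(a\xi a_e)=\frac{d^2P_d(e\xi e)-e\xi e}{d^2-1},
\]
where $P_d$ projects $e\cH e$ onto its $M_d(\bbC)$-central vectors. An $eRe$-central vector in $e\cH e$ gives rise to an $R$-central vector in $\cH$, so $P_d\to0$ strongly. Thus the means of $\langle a\xi_je,\xi_i\rangle$ and $\langle a\xi_ja_e,\xi_i\rangle$ tend to zero as $d\to\infty$. These functions of $a$ are $\|\cdot\|_2$-Lipschitz, uniformly in $d$. By concentration of measure on unitary groups (\cite{GM}), they tend to zero in probability. The algebra $C$ generated by $A_m$ and $a$ has the orthogonal basis consisting of all $e$ and $a_e$. So we can choose $a=a_m$ with
\[
\|E_C(\langle\xi_i,a_m\xi_j\rangle_R)\|_2<1/m,\qquad i,j\le m.
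\]

Let $y$ range over $x_i$ and $\langle\xi_i,a_m\xi_j\rangle_R$, for $i,j\le m$. For each minimal projection $f$ of $C$, approximate the elements $fyf$ in the first factor of a unital subalgebra $M_k(\bbC)\otimes M_k(\bbC)$ of $fRf$. Split $f$ according to an orthonormal basis of maximally entangled vectors. Each resulting projection $q$ satisfies $q(b\otimes1)q=\operatorname{tr}(b)q$. With good enough approximations this gives $A_{m+1}\supseteq C$ such that $\|E_{A_{m+1}'\cap R}(y)-E_C(y)\|_2<1/m$ for all these $y$.

Let $A$ be generated by the $A_m$. Then $E_{A'\cap R}(x_i)\in A$ for all $i$, so $A$ is a masa. Also $\|\langle\xi_i,a_m\xi_j\rangle_A\|_2\le2/m$ for $i,j\le m$.
\end{proof}

\begin{lemma}\label{L.spoil}
Let $(N,r,\cA)$ be admissible, and let $\theta\colon R\to M_2(N)$ be a nonzero $*$-homomorphism that has no nonzero intertwiner with the inclusion $R\subseteq N$. Then there are an extension $(N^+,r,\cA\cup\{A\})$ and a unitary in $M_2(N^+)$ that commutes with $\theta(A)$ and is orthogonal to $M_2(N)$.
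\end{lemma}

\begin{proof}
Let $p=\theta(1)$, and regard $\cK=L^2(M_{1,2}(N))p$ as an $R$-bimodule, with the right action given by $\theta$. None of the $R$-bimodules
\[
L^2N\ominus L^2R,\qquad L^2N\otimes_{Q_{>r}}L^2N,\qquad\cK,\qquad\overline\cK\otimes_D\cK\quad(D\in\cA)
\]
has a nonzero central vector. This follows respectively from \ref{a}, from \ref{b}, from the hypothesis, and from the fact that $D$ is abelian. Apply Lemma~\ref{L.masa} to their sum. The resulting $A$ is a masa of $N$, and it satisfies $A\not\prec_NQ_{>r}$, $A\not\prec\theta(A)$, and $\theta(A)\not\prec D$ for $D\in\cA$. We also have $D\not\prec\theta(A)$ for $D\in\cA$, as one sees by extending $\theta(A)$ to a masa of $pM_2(N)p$ and using the symmetry of $\prec$ for masas.

Let $M_2(N^+)$ be the HNN extension of $M_2(N)$ along the identity map of the abelian algebra $P=\theta(A)\oplus\bbC(1-p)$. The stable letter is the required unitary. Let $D$ be $R$, some $Q_j$, or a member of $\cA\cup\{A\}$, embedded diagonally in $M_2(N)$. Then $D\not\prec P$, so $N\subseteq N^+$ is $D$-mixing by Lemma~\ref{L.HNN}\eqref{1.HNN}. Hence the new triple is an extension.
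\end{proof}

\begin{proposition}\label{P.M}
Every separable tracial von Neumann algebra $P$ embeds into a II$_1$ factor $M$, generated by separable subfactors $Q\subseteq N_0\subseteq N_1\subseteq\cdots$, with the following properties.
\begin{enumerate}
\item\label{1.M} $R'\cap M=\bbC$, and for each $j\ge1$ the conjugation representation of $\Lambda_j$ on $L^2M\ominus\bbC$ has no nonzero finite-dimensional subrepresentation.
\item\label{2.M} Products of four special unitaries are dense in $\rU(M)$.
\item\label{3.M} Suppose that $\theta$ is an irreducible marked embedding of $R$ in $N_k$ that is not equivalent to the inclusion. Then there are a masa $A\subseteq R$ of $M$ and a unitary in $M_2(M)$ that commutes with $\theta(A)$ and is orthogonal to $M_2(N_k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start from $(Q*P,0,\emptyset)$ and form a chain of extensions. Each $N_k$ gives countably many tasks. There is one for each member of a countable dense set of unitaries and, by Lemma~\ref{L.marked}\eqref{1.marked}, one for each class of embeddings as in \eqref{3.M}. By bookkeeping, we treat every task at some stage $l\ge k$, using Lemma~\ref{L.factor} or Lemma~\ref{L.spoil}.

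We must check that Lemma~\ref{L.spoil} still applies at stage $l$. Suppose that $y\in M_{1,2}(N_l)$ satisfies $xy=y\theta(x)$ for all $x\in R$. Its two entries generate a right $N_k$-module that is invariant under $R$. Since $N_k\subseteq N_l$ is $R$-mixing, they lie in $N_k$, and so $y=0$.

This gives \eqref{2.M} and \eqref{3.M}, since \ref{a} passes to the limit. For \eqref{1.M}, a finite-dimensional invariant subspace of $L^2M\ominus L^2Q_j$ generates a $Q_j$-bimodule of finite dimension, so it is zero by \ref{a}. There is no such subspace in $L^2Q_j\ominus\bbC$ either, because $\Lambda_j$ has infinite conjugacy classes.
\end{proof}

\subsection{Automorphisms of the ultrapower}
Fix a lifting ultrafilter $\cU$.

\begin{lemma}\label{L.irreducible}
Let $P_n$ be separable II$_1$ factors, let $q\in\prod_\cU P_n$ be a nonzero projection, and let $\Psi\colon R^\cU\to q(\prod_\cU P_n)q$ be a unital $*$-homomorphism with trivial relative commutant. Suppose that $\Psi\circ\sigma_\gamma^\cU$ is unitarily conjugate to $\Psi$ for both generators $\gamma$ of $\Lambda_0$. Then $\Psi$ has a lift $(\theta_n)$ that consists, mod $\cU$, of irreducible marked embeddings.
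\end{lemma}

\begin{proof}
Take any lift, and let $C_n$ be the relative commutant of $\theta_n(R)$ in the corner defined by $\theta_n(1)$. Then $\prod_\cU C_n=\bbC q$. So $C_n$ has a minimal projection whose normalized trace tends to $1$ along $\cU$. Cutting by it, we obtain an irreducible lift.

Let $[v_n]$ implement $\sigma_\gamma^\cU$, with $v_n$ in the corner defined by $\theta_n(1)$. By uniformity,
\[
\textstyle\lim_\cU\sup_{u\in\rU(R)}\|\theta_n(\sigma_\gamma(u))v_n\theta_n(u)^*-v_n\|_2=0.
\]
Averaging gives a nonzero intertwiner between $\theta_n$ and $\theta_n\circ\sigma_\gamma$. By irreducibility it is a multiple of a unitary of the corner.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.inner}]
By Theorem~\ref{T.lifting}, it suffices to treat a lifting ultrafilter $\cU$ and a factor $M$ as in Proposition~\ref{P.M}. Let $\Phi\colon M^\cU\to qM^\cU q$ be an isomorphism. We show that $q=1$ and that $\Phi$ is inner.

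By \eqref{eq.commutant}, $R^\cU$ has trivial relative commutant in $M^\cU$. So Lemma~\ref{L.irreducible} lifts the restriction of $\Phi$ to $R^\cU$ to marked embeddings in $M$. By Lemma~\ref{L.marked}\eqref{3.marked}, there are $k_n$ such that $\prod_\cU N_{k_n}$ includes $\Phi(R^\cU)$. After increasing $k_n$, it also contains $\Phi(w_\gamma)$ for both generators of $\Lambda_0$. Apply Lemma~\ref{L.irreducible} again, now with target $\prod_\cU N_{k_n}$. We obtain a lift by irreducible marked embeddings $\theta_n$ of $R$ in $N_{k_n}$.

Suppose that, mod $\cU$, $\theta_n$ is not equivalent to the inclusion. Take masas $A_n$ and unitaries $t_n$ as in Proposition~\ref{P.M}\eqref{3.M}. Then $[t_n\theta_n(1)]$ is a unitary of $qM^\cU q$ that commutes with $\Phi(\prod_\cU A_n)$ and is orthogonal to it. This is impossible, since $\prod_\cU A_n$ is a masa of $M^\cU$ by \eqref{eq.commutant}. So $\theta_n$ is equivalent to the inclusion mod $\cU$. It follows that $q=1$. After composing with an inner automorphism, we may assume that $\Phi$ is the identity on $R^\cU$.

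Every $w=[w_{\gamma_n}]$ with $\gamma_n\in\Lambda$ normalizes $R^\cU$. Hence $w^*\Phi(w)$ commutes with $R^\cU$, and $\Phi(w)\in\bbT w$.

Let $u=[u_n]$, where $u_n$ is special and conjugates $\Lambda_{i_n}$ onto $\Lambda_{j_n}$. Put $y=[y_n]=u^*\Phi(u)$. If $w=[w_{\gamma_n}]$ with $\gamma_n\in\Lambda_{i_n}$, then $\Phi$ fixes both $w$ and $uwu^*$ up to scalars, so $wyw^*\in\bbT y$. By Proposition~\ref{P.M}\eqref{1.M}, we can choose $\gamma_n$ such that
\[
\big|\langle w_{\gamma_n}y_nw_{\gamma_n}^*,y_n\rangle-|\tau(y_n)|^2\big|<1/n.
\]
Therefore $|\tau(y)|=1$, that is, $\Phi(u)\in\bbT u$.

By Proposition~\ref{P.M}\eqref{2.M}, every unitary $g\in M^\cU$ is a product of four such $u$, so $\Phi(g)\in\bbT g$. Since $\Phi$ preserves the trace, it fixes $1-2p$ for every projection $p$ with $\tau(p)\ne1/2$. These projections generate $M^\cU$, so $\Phi$ is the identity.
\end{proof}

\section{Ultrapowers that do not absorb $\ell^\infty(\bbN)$}\label{S.center}

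\begin{proof}[Proof of Theorem~\ref{T.center}]
The factors $N_s=R_s\rtimes\Lambda_0$, $s\in\bbT_0$, form a Borel field on $\ell^2(\bbZ^2\rtimes\Lambda_0)$. Write $t\lhd s$ if $R_t$ has a marked embedding in $N_s$. This asserts the existence of finitely many elements of $M_2(N_s)$ satisfying polynomial relations, so $\lhd$ is analytic. By Lemma~\ref{L.marked}\eqref{2.marked} and the Kuratowski--Ulam theorem, it is meager. By Mycielski's theorem (\cite[Theorem~19.1]{Ke}), there is a Cantor set $K\subseteq\bbT_0$ on which $t\lhd s$ implies $t=s$. Fix a diffuse probability measure $\mu$ with support $K$, and put
\[
N=\int_K^\oplus N_s\,d\mu(s),\qquad B=\int_K^\oplus R_s\,d\mu(s),\qquad Z=L^\infty(K,\mu).
\]
Then $B\cong Z\bar\otimes R$, and $Z=B'\cap N$ is the center of $N$. By \eqref{eq.commutant}, both the center of $N^\cU$ and the relative commutant of $B^\cU$ equal $Z^\cU$.

Let $\Phi$ be an automorphism of $N^\cU$, and let $(\theta_n)$ lift its restriction to $B^\cU$. The separable $\mathrm C^*$-algebra $\mathfrak B$ generated by the $u_z$ is dense in $B$, is $\Lambda_0$-invariant, and contains $C(K)$. On $\mathfrak B$, the map $\theta_n$ disintegrates into $*$-homomorphisms $\theta_{n,s}\colon\mathfrak B\to M_2(N_s)$. Put $p_n=\theta_n(1)$, and let $C_n=\int^\oplus C_{n,s}\,d\mu(s)$ be the relative commutant of $\theta_n(\mathfrak B)$ in $p_nM_2(N)p_n$.

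Every element of $B^\cU$ is represented by a sequence in $\mathfrak B$, so $\prod_\cU C_n\subseteq Z^\cU$. By uniformity, the projections of $C_n$ are uniformly close to $Zp_n$. Also $\lim_\cU\|p_n-1_N\|_2=0$. Fix $\e\in(0,1/10)$, and say that a statement holds for \emph{most $s$} if it holds on sets whose measures tend to $1$ along $\cU$. For most $s$, the algebra $C_{n,s}$ has a minimal projection $e_{n,s}$ with $\|e_{n,s}-1_{N_s}\|_2<\e$. Otherwise, measurable selection would produce projections in $C_n$ that stay away from $Zp_n$.

The map $\theta_{n,s}(\cdot)e_{n,s}$ has trivial relative commutant. Its restriction to $C(K)$ is therefore evaluation at some $t\in K$, and it induces an irreducible embedding of $R_t$ in $N_s$. For each generator $\gamma$ of $\Lambda_0$, averaging over $\rU(\mathfrak B)$ gives exact intertwiners $y_n$ between $\theta_n$ and $\theta_n\circ\sigma_\gamma$ on $\mathfrak B$, with $[y_n]=\Phi(w_\gamma)$. For most $s$ we have $e_{n,s}y_{n,s}e_{n,s}\ne0$. The embedding of $R_t$ is then marked, and so $t=s$.

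Thus, for most $s$, we have $\theta_{n,s}(f)e_{n,s}=f(s)e_{n,s}$ for all $f\in C(K)$. Since $\e$ was arbitrary, $\theta_n$ converges along $\cU$ to the identity, uniformly in $\|\cdot\|_2$ on the unit ball of $C(K)$. Hence $\Phi$ fixes $Z^\cU$ pointwise. The last assertion follows, because $\ell^\infty(\bbN)\bar\otimes P$ and $P\oplus P$ have automorphisms that move central projections.
\end{proof}

\section{Concluding remarks}\label{S.concluding}

\subsection*{Matrix ultraproducts}
If $\cU$ is a lifting ultrafilter, then $R^\cU$ does not embed into any $\prod_\cU M_{k_n}(\bbC)$, since $R$ has no finite-dimensional representations. Our argument does not determine the automorphisms of these ultraproducts: Lemma~\ref{L.coding} needs a large matrix algebra that almost commutes with the given unitaries.

\begin{question}
Is it consistent that some tracial ultraproduct of matrix algebras of unbounded size has only inner automorphisms?
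\end{question}

\subsection*{Other models}
The Cohen reals were used mainly through \ref{C2}, which reduces statements about a new real to countably many statements about old ones. We do not know how much of this is necessary.

\begin{question}
Does the failure of CH imply that there is a lifting ultrafilter? Is there one after forcing with a measure algebra of weight $\aleph_2$?
\end{question}

\appendix

\section{Ulam stability in the presence of a center}\label{S.Ulam}

For $B=R$, the following is a form of the stability theorem of Alekseev and Thom (\cite{AT}). The passage through a completely positive map and its dilation follows \cite{DOT}. Here $\cU$ is any nonprincipal ultrafilter on $\bbN$.

\begin{proposition}\label{P.Ulam}
Let $B=A\bar\otimes R$ with $A$ separable and abelian. Every unital $*$-homomorphism $\Psi\colon B^\cU\to\prod_\cU N_n$ of product form lifts.
\end{proposition}

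\begin{proof}
Let $(\varphi_n)$ induce $\Psi$. We write $o(1)$ for a quantity bounded by some $\e_n$ that is independent of the other variables and satisfies $\lim_\cU\e_n=0$. By uniformity, on each bounded set $\varphi_n$ preserves the algebraic operations up to $o(1)$ in $\|\cdot\|_2$.

By saturation, $\Psi$ is uniformly $\|\cdot\|_2$-continuous on bounded sets. Otherwise there would be a bounded sequence with $\lim_\cU\|x_n\|_2=0$ and $\lim_\cU\|\varphi_n(x_n)\|_2>0$. We may assume that $\varphi_n$ is Borel, by precomposing it with a countably valued Borel map that does not increase norms and moves points by less than $1/n$ in $\|\cdot\|_2$. For random elements $Y$ of a fixed bounded set we then have
\begin{equation}\label{eq.mean}
\|\bbE\varphi_n(Y)-\varphi_n(\bbE Y)\|_2=o(1).
\end{equation}
Indeed, by Chebyshev's inequality both expectations are approximated by averages over a fixed large number of independent samples, and $\varphi_n$ almost preserves such averages.

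\emph{Step 1: linearization.} Choose increasing subalgebras $B_m=A_m\otimes M_{k_m}(\bbC)$ with dense union, where $A_m$ is finite-dimensional. Let $X$ be a complex Gaussian element of $B_m$ with independent, identically distributed entries and $\bbE XX^*=1$. If $k_m$ grows fast enough, then the probability that $\|X\|\le3$ tends to $1$. For each $n$ we consider all sufficiently large $m$, so that the complementary event contributes $o(1)$ below. Put $f(X)=\varphi_n(X)$ if $\|X\|\le3$, and $f(X)=0$ otherwise. Write $\approx$ for equality up to $o(1)$ in the norm $(\bbE\|\cdot\|_2^2)^{1/2}$.

If $X'$ is an independent copy of $X$, then $f((X+X')/\sqrt2)\approx(f(X)+f(X'))/\sqrt2$. Let $f=\sum_df_d$ be the Hermite expansion. Integrating over $X'$ gives
\[
\textstyle\sum_d2^{-d/2}f_d\approx2^{-1/2}(f+f_0).
\]
By orthogonality, $f\approx f_1$. The map $f_1\colon B_m\to N_n$ is real-linear. Since $f(iX)\approx if(X)$, the complex-linear map $L(X)=(f_1(X)-if_1(iX))/2$ also satisfies $f\approx L$.

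\emph{Step 2: complete positivity.} Define $\psi\colon B_m\to N_n$ by $\psi(b)=\bbE(L(bX)L(X)^*)$. We have
\[
\psi(b^*c)=\bbE\big(L(b^*X)L(c^*X)^*\big).
\]
This holds for unitaries by invariance of the law of $X$, and in general by sesquilinearity. So $\psi$ is completely positive. For a unitary $u$ we have $L(uX)\approx\varphi_n(u)f(X)$, and \eqref{eq.mean} gives $\|\bbE(f(X)f(X)^*)-1\|_2=o(1)$. By Cauchy--Schwarz, $\|\psi(u)-\varphi_n(u)\|_1=o(1)$.

Let $h=\max(\psi(1),1)^{-1/2}$. Then $\bbE\|(1-h)L(X)\|_2^2\le\|\psi(1)-1\|_1=o(1)$. Replacing $L$ by $hL$, we may therefore assume that $\psi$ is contractive. It follows that $\|\psi(b)-\varphi_n(b)\|_2=o(1)$ on the unit ball of $B_m$. Let $\psi_n$ be a point-weak$^*$ cluster point of the maps $\psi\circ E_{B_m}$ as $m\to\infty$. These are completely positive contractions $B\to N_n$. By continuity and uniformity, $\|\psi_n(b)-\varphi_n(b)\|_2=o(1)$ on the unit ball of $B$.

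\emph{Step 3: dilation.} By Stinespring's construction, $\psi_n=V^*\pi(\cdot)V$. Here $\pi$ is a representation of $B$ by module maps on a right Hilbert $N_n$-module $\cH$, and $V\colon L^2N_n\to\cH$ is a contractive module map. We use the canonical semifinite trace on module maps. Expanding the square gives $\|\pi(u)V-V\psi_n(u)\|_2=o(1)$ for unitaries $u$. So $VV^*$ almost commutes with all $\pi(u)$. It is also almost a projection, since $\|V^*V-1\|_2=o(1)$. Average it over $\pi(\rU(B))$ and take the spectral projection for $[1/2,1]$. This gives a projection $P$ commuting with $\pi(B)$, with $\|P-VV^*\|_2=o(1)$.

Let $W$ be the partial isometry in the polar decomposition of $V^*P$. Then $\|W-V^*\|_2=o(1)$ and $\Tr(P-W^*W)=o(1)$. Let $z$ be the central projection of $N_n$ on which the center-valued dimension of $P-W^*W$ is at most $1$. Then $\tau(1-z)=o(1)$. We can extend $Wz$ to a partial isometry $\widetilde W\colon\cH\to L^2N_n\oplus L^2N_n$ with initial projection $Pz$, by sending the remainder into the second summand. The formula $\theta_n(b)=\widetilde W\pi(b)\widetilde W^*$ defines a $*$-homomorphism into $M_2(N_n)$, and $\|\theta_n(b)-\psi_n(b)\|_2=o(1)$ on the unit ball of $B$.
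\end{proof}

\end{document}
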